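\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\fp{\mathfrak{p}}
\def\k{\mathbf{k}}
\def\ov#1{{\overline{#1}}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Short orbits modulo primes]
{Short orbits modulo primes and multiplicative independence of differences of iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational function of degree at least $2$ over a number field $K$,
and let $\alpha$ be a $K$-rational point with infinite orbit. We prove that
there are at least $N^2/2-O(N\log N)$ primes modulo which the orbit of $\alpha$
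has at most $N$ elements. The main term is the one supplied by the portrait
conjecture of Ingram and Silverman, and our proof is unconditional. It follows
that, for every such $f$ and $\alpha$, the square-root bound of the birthday
heuristic holds for infinitely many primes. We also obtain the corresponding
counting form of the dynamical Zsigmondy conjecture.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $f$ be a rational function of degree at least $2$ over a number field $K$.
Let $\alpha\in\P^1(K)$ be \textit{wandering}, that is, its orbit
$\alpha_0=\alpha$, $\alpha_{n+1}=f(\alpha_n)$ is infinite. Modulo a prime $\fp$
of good reduction, the orbit consists of a tail of length $m\ge 0$ followed by
a cycle of length $n\ge 1$. The pair $(m,n)$ is the \textit{portrait} of
$\alpha$ modulo $\fp$, and $\ell_\fp(\alpha)=m+n$ is the \textit{length} of the
reduced orbit.

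The birthday heuristic predicts that, for a typical map, $\ell_\fp(\alpha)$ is
usually about the square root of the norm of $\fp$. Pollard's rho method
\cite{Pol} rests on this prediction; see also \cite{Bach,BGHKST}. The proven
upper bounds are much weaker. For example, Heath-Brown \cite{HB} has shown that
orbits of $X^2+1$ modulo $p$ have length $O(p/\log\log p)$. For a general map,
we know of no earlier result giving even infinitely many primes $p$ with orbit
length at most $p^{1-\delta}$ for some fixed $\delta>0$.

Ingram and Silverman \cite{IS} have conjectured that all but finitely many
portraits occur modulo some prime. Faber and Granville \cite{FG} have observed
that finitely many values of $m$ or $n$ may have to be excluded, and have found
primitive divisors of the differences $\alpha_{m+n}-\alpha_m$ over $\Q$ for
fixed $n$. Ghioca, Nguyen and Tucker \cite{GhNT} have derived a corrected form
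of the conjecture from Vojta's conjecture. There are $N(N+1)/2$ portraits with
$m+n\le N$, so the conjecture implies
\begin{equation}\label{eq:count}
\#\{\fp:\ \ell_\fp(\alpha)\le N\}\ge \left(\tfrac12+o(1)\right)N^2,
\qquad N\to\infty .
\end{equation}

The dynamical Zsigmondy conjecture is the companion statement for a fixed
target $\beta$. It asserts that, apart from degenerate cases, for every large
$n$ there is a prime modulo which the orbit first reaches $\beta$ at time $n$.
It is known when $\beta$ is preperiodic \cite{FG,IS}, and Gratton, Nguyen and
Tucker \cite{GrNT} have derived it from the $abc$ conjecture. It implies that
the first $N$ terms reach $\beta$ modulo at least $N-O(1)$ primes.
Unconditionally, this number of primes tends to infinity by a theorem of
Silverman \cite{Sil93}, and the quantitative version of Hsia and Silverman
\cite{HS} gives a lower bound of order $\log N$.

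Here we prove \eqref{eq:count}, and its analogue for a fixed target, for all
rational functions. The tool is multiplicative independence: a set of numbers
generating a group of large rank must involve many primes. Independence of a
bounded number of terms of an orbit has been studied in \cite{BOSS,OSSZ,You}.
We need it for almost all of the $N(N+1)/2$ differences at once.

\subsection{Notations}
The following conventions are in force from now on:
\begin{itemize}
\item $K$ is a number field, and $\ov K$ is its algebraic closure in $\C$.
\item $f\in K(X)$ has degree $d\ge2$, its $n$-th iterate is $f^{(n)}$, and
$\alpha_n=f^{(n)}(\alpha)$.
\item $\fp$ is a prime of $K$ at which $f$ has good reduction, and $\Nm\fp$ is
its norm. Congruences are taken in $\P^1$.
\item $\h$ is the absolute logarithmic Weil height.
\item The \textit{rank} of a family of non-zero numbers is the rank of the
multiplicative group they generate.
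\item A point is \textit{exceptional} if its backward orbit under $f$ is
finite. There are at most two such points, and they are periodic and totally
ramified.
\item $\|\k\|$ is the sum of the absolute values of the entries of $\k$.
\end{itemize}
Constants implied by $O$, $\ll$, $\gg$ and $\asymp$ may depend on $K$ and $f$,
and on $\beta$ or $g_1,\ldots,g_s$ where these occur. They never depend on
$\alpha$, $N$ or $\k$.

\subsection{Main results}
Our first result establishes \eqref{eq:count}, uniformly in the starting point.

\begin{theorem}\label{thm:short}
There is a constant $C=C(K,f)$ such that, for every wandering
$\alpha\in\P^1(K)$ and every integer $N\ge2$,
$$
\#\{\fp:\ \ell_\fp(\alpha)\le N\}\ge \tfrac12N^2-CN\log N .
$$
\end{theorem}

In particular, the birthday bound holds infinitely often.

\begin{corollary}\label{cor:rho}
For every wandering $\alpha\in\P^1(K)$ and every $\varepsilon>0$, there are
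infinitely many primes $\fp$ with
$$
\ell_\fp(\alpha)\le(1+\varepsilon)\sqrt{\frac{2\,\Nm\fp}{\log \Nm\fp}} .
$$
\end{corollary}

We deduce Theorem~\ref{thm:short} from the next result, in which $\alpha$ may
have any degree over $K$.

\begin{theorem}\label{thm:diff}
There is a constant $C=C(K,f)$ with the following property. If $N\ge1$ and
$\alpha\in\ov K$ satisfies $\h(\alpha)\ge CN^6$, then the differences
$\alpha_j-\alpha_i$, $0\le i<j\le N$, are defined and non-zero, and have rank
at least $N^2/2-CN$.
\end{theorem}

The main term is optimal, as there are only $N(N+1)/2$ differences.
Theorem~\ref{thm:diff} is a bounded height statement of the kind proved by
Bombieri, Masser and Zannier \cite{BMZ} for a fixed curve in a torus. Our curve
varies with $N$ and has degree at least $d^N$, yet the height bound is
polynomial in $N$. This is what the application needs, because a wandering
orbit passes such a bound after $O(\log N)$ steps.

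For a fixed target we have the following.

\begin{theorem}\label{thm:zsig}
Let $\beta\in\P^1(K)$ be non-exceptional. There is a constant $C=C(K,f,\beta)$
such that, for every wandering $\alpha\in\P^1(K)$ and every integer $N\ge 2$,
$$
\#\{\fp:\ \alpha_n\equiv\beta \bmod \fp\text{ for some }0\le n\le N\}
\ge N-\frac{4\log N}{\log d}-C .
$$
\end{theorem}

The condition on $\beta$ is necessary: an orbit of a polynomial meets $\infty$
modulo only finitely many primes. Theorem~\ref{thm:zsig} comes from a
counterpart of Theorem~\ref{thm:diff}. Recall that rational functions are
\textit{multiplicatively independent modulo constants} if no non-trivial finite
product of integer powers of them is constant.

\begin{theorem}\label{thm:fixed}
Let $g_1,\ldots,g_s\in K(X)^*$ be such that the functions $g_j\circ f^{(n)}$,
$1\le j\le s$, $n\ge0$, are multiplicatively independent modulo constants.
There is a constant $C=C(K,f,g_1,\ldots,g_s)$ with the following property. If
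$N\ge1$ and $\alpha\in\ov K$ satisfies $\h(\alpha)\ge CN^4$, then the numbers
$g_j(\alpha_n)$, $1\le j\le s$, $0\le n<N$, are defined and non-zero, and have
rank at least $sN-C$.
\end{theorem}

To prove Theorems~\ref{thm:diff} and~\ref{thm:fixed}, we write a multiplicative
relation as $R(\alpha)=1$ and expand the rational function $R$ at a repelling
periodic point. The height of $\alpha$ is then bounded in terms of the order of
vanishing of $R-1$ at that point. The main work is to show that this order is
polynomial in $N$, although the degree of $R$ may be exponentially large or
larger. Neither Roth's theorem nor linear forms in logarithms are used.

We do not prove the two conjectures themselves, since our method does not show
that the primes found have distinct portraits or distinct first hitting times.
The following would be a further step.

\begin{problem}
Can the error terms in Theorems~\ref{thm:short} and~\ref{thm:zsig} be reduced
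to $O(N)$ and $O(1)$, respectively?
\end{problem}

\section{Preliminaries}

\subsection{On heights of iterates}
The canonical height $\hat\h$ of $f$ satisfies $\hat\h=\h+O(1)$ and
$\hat\h\circ f=d\,\hat\h$ on $\P^1(\ov K)$, and it vanishes exactly at the
preperiodic points; see \cite[Section~3.4]{Sil07}. By Northcott's theorem, it
is bounded below by a positive constant on the wandering points of $\P^1(K)$.
The next lemma follows at once.

\begin{lemma}\label{lem:heights}
\begin{itemize}
\item[(a)] $\h(\alpha_n)\ll d^n(\h(\alpha)+1)$ for $\alpha\in\P^1(\ov K)$ and
$n\ge0$.
\item[(b)] Given a finite subset of $\P^1(\ov K)$, if $\h(\alpha)$ is large
enough, then the points $\alpha_n$, $n\ge 0$, are distinct and avoid this set.
\item[(c)] There is a constant $c$ such that $\h(\alpha_m)\ge t$ whenever
$\alpha\in\P^1(K)$ is wandering, $t\ge1$ and $m\ge\log t/\log d+c$.
\end{itemize}
\end{lemma}

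\subsection{On multiplicative relations and Taylor expansions}
For a place $v$ of a number field $L$, let $|\cdot|_v$ extend the usual
absolute value of $\Q$ below $v$, and let $\C_v$ be the completion of an
algebraic closure of $L_v$. Put $n_v=[L_v:\Q_v]/[L:\Q]$, so that
$\h(x)=\sum_v n_v\log^+|x|_v$. Let $\eta_v=2$ for infinite $v$ and $\eta_v=1$
for finite $v$.

Let $\gamma\in\ov K$, and let $u_1,\ldots,u_M\in\ov K(X)$ have expansions
$$
u_i=1+\sum_{l\ge1}c_{il}(X-\gamma)^l .
$$
We say that this family has \textit{size at most $H$ at $\gamma$} if, for some
number field $L$ containing $\gamma$ and over which the $u_i$ are defined,
there are real numbers $\sigma_v\ge1$, almost all equal to $1$, with
$$
|c_{il}|_v\le\sigma_v^l\quad\text{for all }i,l,v,
\qquad\text{and}\qquad \sum_v n_v\log\sigma_v\le H .
$$
This property persists when $L$ is enlarged. For $\k\in\Z^M$ we write
$R_\k=u_1^{k_1}\cdots u_M^{k_M}$.

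The following lemma is an instance of the classical method of Runge and
Sprind\v zuk, which combines a power series expansion with the product formula;
compare \cite{Bom}. We need its dependence on all the parameters.

\begin{lemma}\label{lem:runge}
Let $u_1,\ldots,u_M$ have size at most $H$ at $\gamma$. Suppose that $R=R_\k$
is non-constant, and put $J=\ord_\gamma(R-1)$. If $\alpha\in\ov K$ is not a
zero or pole of any $u_i$, then
$$
\h(\alpha)\le \h(R(\alpha))+(2J+1)\bigl(H+\log(8\|\k\|)\bigr)
+\h(\gamma)+2\log2 .
$$
\end{lemma}

\begin{proof}
We may assume that $\alpha\in L$ and $\alpha\ne\gamma$. Put $r_v=1/\sigma_v$
for finite $v$ and $r_v=1/(8\|\k\|\sigma_v)$ for infinite $v$. Then
$$
H_1:=\sum_vn_v\log(1/r_v)\le H+\log(8\|\k\|).
$$
We claim that
\begin{equation}\label{eq:local}
|R(\gamma+z)-1|_v\le |z|_v/r_v\qquad\text{for } z\in\C_v,\ |z|_v<r_v .
\end{equation}
For finite $v$ this holds for each $u_i$, and hence for $R$ by the ultrametric
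inequality. For infinite $v$ we have
$|u_i(\gamma+z)-1|_v\le2\sigma_v|z|_v<1/4$, so
$|\log u_i(\gamma+z)|_v\le4\sigma_v|z|_v$. Thus $R(\gamma+z)=\exp y$ with
$|y|_v\le|z|_v/(2r_v)<1/2$, and \eqref{eq:local} follows.

Write $R(\gamma+z)=1+\sum_{l\ge J}a_lz^l$. By \eqref{eq:local} and Cauchy's
inequality, $|a_l|_v\le r_v^{-l}$. In particular, $\h(a_J)\le JH_1$. Now let
$z=\alpha-\gamma$.

If $R(\alpha)\ne1$, then \eqref{eq:local} shows that, at every place,
$$
\log^+|1/z|_v\le\log^+|1/(R(\alpha)-1)|_v+\log(1/r_v).
$$
Summing over $v$ gives $\h(z)\le\h(R(\alpha))+\log2+H_1$.

If $R(\alpha)=1$ and $|z|_v<r_v/\eta_v$, then
$$
|a_Jz^J|_v=\Bigl|\sum_{l>J}a_lz^l\Bigr|_v\le\eta_v(|z|_v/r_v)^{J+1}.
$$
So, when $R(\alpha)=1$, we have at every place
$$
\log^+|1/z|_v\le\log^+|1/a_J|_v+(J+1)\log(1/r_v)+\log\eta_v .
$$
Summing over $v$ gives $\h(z)\le(2J+1)H_1+\log2$.

In both cases we conclude from $\h(\alpha)\le\h(z)+\h(\gamma)+\log2$.
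\end{proof}

The exponents in a multiplicative relation are not bounded in advance. As in
\cite{BMZ}, we use Dirichlet's theorem to pass to an approximate relation with
bounded exponents.

\begin{lemma}\label{lem:criterion}
Let $D\ge1$ be an integer, and let $T\ge\max\{1,M\log(2MD)\}$. Suppose that:
\begin{itemize}
\item[(i)] $u_1,\ldots,u_M$ have size at most $T$ at $\gamma$;
\item[(ii)] $R_\k$ is non-constant and $\ord_\gamma(R_\k-1)\le T$ whenever
$0<\|\k\|\le M(2MD)^M$;
\item[(iii)] $\alpha\in\ov K$ is not a zero or pole of any $u_i$, and
$\h(u_i(\alpha))\le D\,\h(\alpha)$ for all $i$.
\end{itemize}
If $\h(\alpha)>34T^2+2\h(\gamma)$, then $u_1(\alpha),\ldots,u_M(\alpha)$ are
multiplicatively independent.
\end{lemma}

\begin{proof}
Suppose that $\prod_i u_i(\alpha)^{m_i}=1$ with $m=\max_i|m_i|>0$, and put
$Q=2MD$. By Dirichlet's theorem, there are integers $q,k_1,\ldots,k_M$ with
$1\le q\le Q^M$ and $|k_i-qm_i/m|\le1/Q$. Then $\max_i|k_i|=q$, so
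$0<\|\k\|\le MQ^M$. Since
$$
R_\k(\alpha)^m=\prod_iu_i(\alpha)^{mk_i-qm_i},
$$
we get $\h(R_\k(\alpha))\le MD\,\h(\alpha)/Q=\h(\alpha)/2$. Also
$\log(8\|\k\|)\le4T$. Lemma~\ref{lem:runge} now gives
$$
\h(\alpha)/2\le5T(2T+1)+\h(\gamma)+2\log2\le17T^2+\h(\gamma),
$$
contrary to the hypothesis.
\end{proof}

\subsection{On Poincar\'e functions}\label{sec:poincare}
We use three classical facts; see \cite[Sections~4, 8 and~14]{Mil}. First, $f$
has infinitely many repelling cycles in $\P^1(\C)$. Second, if $\gamma\in\C$ is
a repelling fixed point of $f^{(e)}$ with multiplier $\lambda$, then there is a
meromorphic function $\Psi$ on $\C$ with
$$
\Psi(0)=\gamma,\qquad\Psi'(0)=1,\qquad\Psi(\lambda w)=f^{(e)}(\Psi(w)).
$$
Third, the images of any neighbourhood of a repelling periodic point under the
iterates of $f^{(e)}$ cover all non-exceptional points.

A forward orbit contains at most one cycle. We can therefore fix a repelling
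cycle which is \textit{disjoint from the forward orbits of $\infty$ and of all
critical points}. When functions $g_1,\ldots,g_s$ are given, we also require
it to avoid their zeros and poles. Let $e$ be its exact period and $\lambda$
its multiplier. We label its points $\gamma_n\in\ov K$, $n\in\Z$, so that
$\gamma_{n+1}=f(\gamma_n)$, and we put
$$
\gamma=\gamma_0,\qquad \mu=|\lambda|^{1/e}>1 .
$$

For $n=qe+a$ with $q\in\Z$ and $0\le a<e$, define
$Y_n(w)=f^{(a)}(\Psi(\lambda^qw))$. Then, for all $n\in\Z$,
$$
Y_{n+1}=f\circ Y_n,\quad Y_{n+e}(w)=Y_n(\lambda w),\quad
Y_n(0)=\gamma_n,\quad |Y_n'(0)|\asymp\mu^n .
$$
On each compact subset of $\C$ we have
\begin{equation}\label{eq:asymp}
Y_n(w)=\gamma_n+Y_n'(0)w+O(\mu^{2n}),\qquad n\to-\infty .
\end{equation}
The image of $Y_n$ contains a neighbourhood of $\gamma_n$ and is stable under
$f^{(e)}$. Hence $Y_n$ takes every non-exceptional value.

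We use the Schwarz lemma in the following form. If $G$ is holomorphic on
$|w|\le2r$ and $|w_0|\le r$, then
\begin{equation}\label{eq:schwarz}
|G(w_0)|\le2^{-\ord_0G}\max_{|w|=2r}|G(w)| .
\end{equation}

\subsection{On orders of vanishing at a repelling point}
The next lemma is the key step towards Theorem~\ref{thm:diff}.

\begin{lemma}\label{lem:zero-diff}
There is an integer $b_0\ge1$ with the following property. Let $N\ge b_0$, and
let $\k=(k_{ij})$ be a non-zero integer vector indexed by the pairs with
$i\ge0$ and $i+b_0\le j\le N$. Let $k_*$ be an integer with $|k_*|\le\|\k\|$,
and suppose that
$$
R=(X-\gamma)^{k_*}\prod_{i,j}\bigl(f^{(j)}-f^{(i)}\bigr)^{k_{ij}}
$$
has neither a zero nor a pole at $\gamma$. Then $R$ is non-constant, and
$$
\ord_\gamma(R-R(\gamma))\ll N^3+\log\|\k\| .
$$
\end{lemma}

\begin{proof}
After rescaling, we find a point in a fixed disc at which exactly one factor of
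$R$ vanishes and the others are not too small.

\smallskip
\textbf{Step 1}: choice of base points.
Let $a,a'\in\{0,\ldots,e-1\}$. As $\gamma_{a'}$ is not a critical value, it has
$d\ge2$ distinct preimages, and only one of them is in the cycle. Let $\theta$
be another one. It is not periodic, hence not exceptional, so there is
$\omega=\omega_{a,a'}\in\C$ with $Y_{a-1}(\omega)=\theta$. Then $\omega\ne0$
and $Y_a(\omega)=\gamma_{a'}$.

Every $Y_n(\omega)$ is eventually mapped into the cycle, so
$Y_n(\omega)\ne\infty$. The points $Y_n(\omega)$ with $n<a$ have $\theta$ in
their forward orbits, so they are not periodic. Hence they lie outside the
cycle and are pairwise distinct. Moreover, $Y_a'(\omega)\ne0$. Indeed,
$Y_a=f^{(a-n)}\circ Y_n$, where $Y_n$ is unramified at $\omega$ for very
negative $n$, and no iterate of $f$ is ramified over $\gamma_{a'}$.

Let $r=1+\max|\omega_{a,a'}|$. By \eqref{eq:asymp}, only finitely many $Y_n$
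with $n<e$ have poles in $|w|\le3r$. Choose a non-zero polynomial $P$,
vanishing only at these poles, such that all $PY_n$ with $n<e$ are holomorphic
on $|w|\le3r$. These functions are uniformly bounded there, and
$P(\omega_{a,a'})\ne0$.

\smallskip
\textbf{Step 2}: separation.
We claim that there is a closed disc $U=U_{a,a'}$ with centre $\omega$ and
radius at most $1$ such that, for $w\in U$ and all integers $m<n<a$,
\begin{equation}\label{eq:sep}
|Y_n(w)-Y_m(w)|\gg\mu^n,\qquad |Y_n(w)-\gamma_n|\gg\mu^n .
\end{equation}
Start with any such disc not containing $0$. If $m\not\equiv n\pmod e$, then
$\gamma_m\ne\gamma_n$. If $m\equiv n\pmod e$, then
$$
|Y_n'(0)-Y_m'(0)|=|Y_n'(0)|\,|1-\lambda^{(m-n)/e}|\gg\mu^n .
$$
So \eqref{eq:asymp} gives \eqref{eq:sep} for all sufficiently negative $n$.
For each of the finitely many remaining $n<a$, Step~1 shows that $Y_n(\omega)$
lies outside the compact set formed by the cycle and the points $Y_m(\omega)$,
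$m<n$. The functions $Y_m$, $m<a$, are equicontinuous at $\omega$, so the claim
follows on shrinking $U$.

We shrink $U$ further so that $P$ and $Y_a'$ do not vanish on it, and so that
$\omega$ is the only zero of $Y_a-\gamma_{a'}$ in it. As $m\to-\infty$ with
$m\equiv a'\pmod e$, the functions $Y_m$ tend to $\gamma_{a'}$ locally
uniformly. By Rouch\'e's theorem, there is $b_0\ge1$, which we take to be the
same for all $a,a'$, with the following property. If $m\le a-b_0$ and
$m\equiv a'\pmod e$, then $Y_a-Y_m$ has a zero $w_0\in U$, and
\begin{equation}\label{eq:simple}
|Y_a'(w_0)-Y_m'(w_0)|\gg1 .
\end{equation}

\smallskip
\textbf{Step 3}: the Schwarz lemma.
Choose $(i_0,j_0)$ with $k_{i_0j_0}\ne0$ and $j_0$ maximal. Write $j_0=qe+a$
with $0\le a<e$, and put $m_0=i_0-qe\le a-b_0$. Choose $a'\equiv m_0\pmod e$,
and let $w_0\in U_{a,a'}$ be the zero of $Y_a-Y_{m_0}$ found in Step~2.

Put $\widetilde R=R\circ Y_{-qe}$. Since $f^{(n)}\circ Y_{-qe}=Y_{n-qe}$, we
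can write
$$
\widetilde R=\prod_{\nu=0}^{\nu_1}E_\nu^{\,l_\nu},\qquad
\nu_1\le N^2+1,\qquad \sum_\nu|l_\nu|\le4\|\k\|,
$$
where $E_0,\ldots,E_{\nu_1}$ are the functions
$$
P,\qquad P\cdot(Y_{-qe}-\gamma),\qquad
P\cdot(Y_{j-qe}-Y_{i-qe})\quad(k_{ij}\ne0).
$$
We number them so that $E_0=P\cdot(Y_a-Y_{m_0})$ and $l_0=k_{i_0j_0}$.
Consider
$$
G=\frac{\widetilde R'}{\widetilde R}\prod_\nu E_\nu
=\sum_\nu l_\nu E_\nu'\prod_{\nu'\ne\nu}E_{\nu'} .
$$
The $E_\nu$ and their derivatives are holomorphic and uniformly bounded on
$|w|\le2r$. Hence $G$ is holomorphic there, and
\begin{equation}\label{eq:upper}
\max_{|w|=2r}|G(w)|\le\|\k\|\exp(O(N^2)).
\end{equation}

We next check that $|E_\nu(w_0)|\gg\mu^{-N}$ for $\nu\ne0$. All indices of the
functions $Y_n$ involved lie between $-N$ and $a$, and $-qe<a$. We have
$|P(w_0)|\gg1$. For the factors not involving $Y_a$, the bound follows directly
from \eqref{eq:sep}. Any other factor is $P\cdot(Y_a-Y_m)$ with $m<a$ and
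$m\ne m_0$. Its value at $w_0$ is $P(w_0)(Y_{m_0}(w_0)-Y_m(w_0))$, so
\eqref{eq:sep} applies again.

Since $E_0(w_0)=0$, these bounds and \eqref{eq:simple} give
\begin{equation}\label{eq:lower}
|G(w_0)|=|l_0E_0'(w_0)|\prod_{\nu\ne0}|E_\nu(w_0)|\ge\exp(-O(N^3)).
\end{equation}
In particular, $R$ is non-constant. As $Y_{-qe}$ is a local isomorphism sending
$0$ to $\gamma$, we have $\ord_0G\ge\ord_\gamma(R-R(\gamma))-1$. The lemma now
follows from \eqref{eq:schwarz}, \eqref{eq:upper} and \eqref{eq:lower}.
\end{proof}

For a fixed family of functions, the bound does not involve $N$.

\begin{lemma}\label{lem:zero-fixed}
Let $g_1,\ldots,g_s$ be as in Theorem~\ref{thm:fixed}. If
$R=\prod_{n,j}(g_j\circ f^{(n)})^{k_{nj}}$ is a finite product with $\k\ne0$,
then
$$
\ord_\gamma(R-R(\gamma))\ll\log(2\|\k\|).
$$
\end{lemma}

\begin{proof}
Put $F=f^{(e)}$, and let $G_1,\ldots,G_t$ be the functions $g_j\circ f^{(a)}$,
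$0\le a<e$. To a vector $\mathbf l\in\Z[Z]^t$ with entries
$l_i=\sum_{q\ge0}l_{qi}Z^q$ we attach the meromorphic function
$$
W_{\mathbf l}(w)=\prod_{q,i}G_i(\Psi(\lambda^{-q}w))^{l_{qi}} .
$$
Write $R$ as a product of powers of the $G_i\circ F^{(q)}$, and let $q_0$ be
the largest $q$ that occurs. Then
\begin{equation}\label{eq:rescale}
R(\Psi(\lambda^{-q_0}w))=W_{\mathbf l}(w),
\end{equation}
where $\mathbf l(0)\ne0$ and $\sum|l_{qi}|=\|\k\|$. We first show that, when
$\mathbf l(0)\ne0$, the function $W_{\mathbf l}$ has a zero or pole in a disc
independent of $\mathbf l$.

For $\omega\in\C^*$, let $\mathbf m_\omega$ be the vector with entries
$$
m_{\omega,i}=\sum_{q\in\Z}\ord_{\lambda^q\omega}(G_i\circ\Psi)\,Z^q,
\qquad 1\le i\le t .
$$
These are Laurent series, because $G_i\circ\Psi$ has no zeros or poles near
$0$. They are in fact rational. To see this, put $x=\Psi(\omega)$, and write
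$\deg_y$ for the local degree at $y$. For $q\ge0$, the coefficient of $Z^q$ is
$$
\deg_\omega\Psi\cdot\deg_xF^{(q)}\cdot\ord_{F^{(q)}(x)}G_i .
$$
If $x$ is wandering, this vanishes for large $q$. Otherwise, $x$ has some
eventual period $b$ under $F$, and for large $q$, replacing $q$ by $q+b$
multiplies the coefficient by a fixed integer. Thus
$\mathbf m_\omega\in\Q(Z)^t$. Note that $\ord_{\lambda^q\omega}W_{\mathbf l}$
is the coefficient of $Z^q$ in the scalar product
$\mathbf m_\omega\cdot\mathbf l$.

The vectors $\mathbf m_\omega$ span $\Q(Z)^t$. If not, $W_{\mathbf l}$ has no
zeros or poles for some $\mathbf l\ne0$. As in \eqref{eq:rescale}, we have
$W_{\mathbf l}(w)=R_1(\Psi(\lambda^{-q_1}w))$ for some $q_1\ge0$ and some
non-trivial product $R_1$ of powers of the $g_j\circ f^{(n)}$. By hypothesis,
$R_1$ is non-constant. Its zeros and poles are omitted by $\Psi$, so they are
exceptional. Hence there are exactly two exceptional points, and they support
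the divisor of $R_1$. But then $(R_1\circ f)R_1^{\pm d}$ is constant for one
choice of sign, which contradicts the hypothesis.

Choose $\omega_1,\ldots,\omega_t$ such that the matrix $\mathbf M$ with rows
$\mathbf m_{\omega_1},\ldots,\mathbf m_{\omega_t}$ is invertible. Choose an
integer $q_2$ such that $Z^{q_2}\mathbf M^{-1}$ has entries in $\Q[[Z]]$. If
$\mathbf l(0)\ne0$, then $\mathbf M\mathbf l\notin Z^{q_2+1}\Q[[Z]]^t$.
Therefore $W_{\mathbf l}$ has a zero or pole $w_0$ with
$$
|w_0|\le r:=|\lambda|^{q_2}\max_i|\omega_i| .
$$

Let $\Omega$ be the set of zeros and poles in $|w|\le2r$ of all the functions
$G_i(\Psi(\lambda^{-q}w))$, $q\ge0$. These functions tend to non-zero constants
locally uniformly as $q\to\infty$. So $\Omega$ is finite, and their logarithmic
derivatives, multiplied by $P(w)=\prod_{\xi\in\Omega}(w-\xi)$, are holomorphic
and uniformly bounded on $|w|\le2r$.

Now take $\mathbf l$ from \eqref{eq:rescale}. The function
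$G=PW_{\mathbf l}'/W_{\mathbf l}$ is holomorphic and satisfies $|G|\ll\|\k\|$
on $|w|\le2r$, while
$$
|G(w_0)|=|P'(w_0)\ord_{w_0}W_{\mathbf l}|\gg1 .
$$
Since $\ord_0G\ge\ord_\gamma(R-R(\gamma))-1$, the lemma follows from
\eqref{eq:schwarz}.
\end{proof}

\section{Proofs of the main results}

\subsection{Preliminary discussion}\label{sec:pre}
We keep the cycle chosen in Section~\ref{sec:poincare}, and we let $L$ be a
finite extension of $K$ containing it. There are numbers $c_v\ge1$, indexed by
the places of $L$ and almost all equal to $1$, such that for all $n$ and all
$x\in\C_v$ with $|x-\gamma_n|_v<1/c_v$,
\begin{equation}\label{eq:lip}
|f(x)-\gamma_{n+1}|_v\le c_v|x-\gamma_n|_v,\qquad
\left|\frac{g_j(x)}{g_j(\gamma_n)}-1\right|_v\le c_v|x-\gamma_n|_v .
\end{equation}
(The second inequality is needed only when $g_1,\ldots,g_s$ are given.) Indeed,
each of the finitely many functions on the left has the form $zP_1(z)/P_2(z)$,
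where $z=x-\gamma_n$, $P_1,P_2\in L[z]$ and $P_2(0)=1$. One can take $c_v=1$ at
every finite place at which all their coefficients are integral. By induction,
\begin{equation}\label{eq:iter}
|f^{(n)}(x)-\gamma_n|_v\le c_v^n|x-\gamma|_v
\qquad\text{if } |x-\gamma|_v<c_v^{-N},\ 0\le n\le N .
\end{equation}

To pass from ranks to primes, write $f=[F_1:F_2]$ with coprime binary forms
$F_1,F_2$ of degree $d$ over $K$. Fix a finite set $S$ of places of $K$,
containing the infinite ones, such that the ring $O_S$ of $S$-integers is
principal, the coefficients of $F_1,F_2$ lie in $O_S$, and their resultant is a
unit of $O_S$. For $\alpha\in\P^1(K)$, write $\alpha=[A_0:B_0]$ with coprime
$A_0,B_0\in O_S$, and put
$$
A_{n+1}=F_1(A_n,B_n),\qquad B_{n+1}=F_2(A_n,B_n).
$$
Then $\alpha_n=[A_n:B_n]$, and $A_n,B_n$ are coprime in $O_S$. By the $S$-unit
theorem, if a finite family of non-zero elements of $O_S$ has rank $\rho$, then
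at least $\rho-\#S$ primes outside $S$ divide its product.

\subsection{Proof of Theorem~\ref{thm:diff}}
By Lemma~\ref{lem:heights}(b), for large $C$ the points $\alpha_n$ are distinct
and differ from $\infty$ and $\gamma$. Let $b_0$ be as in
Lemma~\ref{lem:zero-diff}. We may assume that $N\ge b_0$, since otherwise the
rank bound is trivial for large $C$. We consider the pairs $(i,j)$ with $i\ge0$
and $i+b_0\le j\le N$. Their number $M$ satisfies $M\le N^2$ and
$M=N^2/2+O(N)$.

For each pair, let $\kappa_{ij}(X-\gamma)^{\delta_{ij}}$ be the first non-zero
term in the expansion of $f^{(j)}-f^{(i)}$ at $\gamma$. Explicitly,
$$
(\delta_{ij},\kappa_{ij})=
\begin{cases}
(0,\ \gamma_j-\gamma_i)&\text{if } e\nmid j-i,\\
\bigl(1,\ f'(\gamma_0)\cdots f'(\gamma_{i-1})(\lambda^{(j-i)/e}-1)\bigr)
&\text{if } e\mid j-i .
\end{cases}
$$
Thus $\h(\kappa_{ij})\ll N$. Moreover, all the $\kappa_{ij}$ lie in the group
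generated by $O(1)$ fixed numbers and the numbers $\lambda^q-1$, $1\le q\le N$.
So they have rank at most $N+O(1)$. We apply Lemma~\ref{lem:criterion} to
$$
u_{ij}=\frac{f^{(j)}-f^{(i)}}{\kappa_{ij}(X-\gamma)^{\delta_{ij}}} .
$$

By \eqref{eq:iter} and Cauchy's inequality, for $l\ge1$ the coefficient of
$(X-\gamma)^l$ in $f^{(j)}-f^{(i)}$ has $v$-adic absolute value at most
$\eta_vc_v^{Nl}$. Hence the corresponding coefficient of $u_{ij}$ is bounded by
$\sigma_v^l$, where
$$
\sigma_v=\eta_vc_v^{2N}\prod_{i,j}\max\{1,|\kappa_{ij}|_v^{-1}\} .
$$
So the family $(u_{ij})$ has size $O(N^3)$ at $\gamma$.

As $\h(\alpha)\ge1$, Lemma~\ref{lem:heights}(a) gives
$\h(u_{ij}(\alpha))\le D\,\h(\alpha)$ with an integer $D\ll d^N$. Then
$M\log(2MD)\ll N^3$. For $0<\|\k\|\le M(2MD)^M$, Lemma~\ref{lem:zero-diff}
shows that $R_\k$ is non-constant and that $\ord_\gamma(R_\k-1)\ll N^3$.

Therefore Lemma~\ref{lem:criterion} applies with some $T\ll N^3$. For large
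$C$, the $M$ numbers $u_{ij}(\alpha)$ are multiplicatively independent. They
lie in the group generated by the differences $\alpha_j-\alpha_i$, the numbers
$\kappa_{ij}$ and $\alpha-\gamma$. Hence the differences have rank at least
$M-N-O(1)=N^2/2-O(N)$. \qed

\subsection{Proof of Theorem~\ref{thm:short}}
By Lemma~\ref{lem:heights}(c), there is an integer $m$ with
$0\le m\ll\log N$ such that $\h(\alpha_m)\ge C_0N^6$, where $C_0$ is the
constant of Theorem~\ref{thm:diff}. We may assume that $m<N$, as otherwise $N$
is bounded. Theorem~\ref{thm:diff}, applied to $\alpha_m$ and $N-m$, shows that
the numbers
$$
\alpha_j-\alpha_i=\frac{A_jB_i-A_iB_j}{B_iB_j},\qquad m\le i<j\le N,
$$
have rank at least $N^2/2-O(N\log N)$. The numbers $B_m,\ldots,B_N$ have rank
at most $N+1$. So the elements $A_jB_i-A_iB_j$ of $O_S$ also have rank at least
$N^2/2-O(N\log N)$.

By Section~\ref{sec:pre}, at least $N^2/2-O(N\log N)$ primes $\fp\notin S$
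divide one of these elements. For each such prime,
$\alpha_i\equiv\alpha_j\pmod\fp$ for some $i<j\le N$, and so
$\ell_\fp(\alpha)\le N$. \qed

\subsection{Proof of Corollary~\ref{cor:rho}}
Since $\alpha$ is wandering, only finitely many primes satisfy
$\ell_\fp(\alpha)\le N$. For large $N$, let $\fp_N$ be one of largest norm
among them. By Theorem~\ref{thm:short} and the prime ideal theorem,
$\Nm\fp_N\to\infty$ and
$$
\frac{\Nm\fp_N}{\log\Nm\fp_N}\ge\left(\tfrac12+o(1)\right)N^2
\ge\left(\tfrac12+o(1)\right)\ell_{\fp_N}(\alpha)^2
$$
as $N\to\infty$. This gives the assertion. \qed

\subsection{Proof of Theorem~\ref{thm:fixed}}
For large $C$, the numbers $g_j(\alpha_n)$ are defined and non-zero by
Lemma~\ref{lem:heights}(b). We apply Lemma~\ref{lem:criterion} to the $M=sN$
functions
$$
u_{nj}=\frac{g_j\circ f^{(n)}}{g_j(\gamma_n)},\qquad 0\le n<N,\ 1\le j\le s .
$$
By \eqref{eq:lip} and \eqref{eq:iter}, we have $|u_{nj}(x)-1|_v\le1$ for
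$|x-\gamma|_v<c_v^{-N}$. So we may take $\sigma_v=c_v^N$, and the family has
size $O(N)$ at $\gamma$. By Lemma~\ref{lem:heights}(a), we may take
$D\ll d^N$, and then $M\log(2MD)\ll N^2$. For $0<\|\k\|\le M(2MD)^M$, the
function $R_\k$ is non-constant by hypothesis, and Lemma~\ref{lem:zero-fixed}
gives $\ord_\gamma(R_\k-1)\ll N^2$.

Thus Lemma~\ref{lem:criterion} applies with some $T\ll N^2$. For large $C$, the
numbers $u_{nj}(\alpha)$ are multiplicatively independent. There are at most
$se$ distinct numbers $g_j(\gamma_n)$, so the numbers $g_j(\alpha_n)$ have rank
at least $sN-se$. \qed

\subsection{Proof of Theorem~\ref{thm:zsig}}
Conjugating by a linear fractional transformation over $K$, we may assume that
$\beta=0$. This affects only a finite set of primes, which does not depend on
$\alpha$. Put $g(X)=F_1(X,1)/X^d$.

Let $\Delta_n$ be the pull-back of the divisor $(0)$ under $f^{(n)}$, and let
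$\mathcal Z_n$ be the union of the supports of $\Delta_0,\ldots,\Delta_n$. The
divisor of $g\circ f^{(n)}$ is $\Delta_{n+1}-d\Delta_n$. The support of
$\Delta_{n+1}$ is not contained in $\mathcal Z_n$, since otherwise
$f^{-1}(\mathcal Z_n)\subseteq\mathcal Z_n$ and $0$ would be exceptional. So
$g\circ f^{(n)}$ has a zero which is neither a zero nor a pole of any
$g\circ f^{(i)}$ with $i<n$. Hence these functions are multiplicatively
independent modulo constants, and Theorem~\ref{thm:fixed} applies to $g$, with
some constant $C_0$.

By Lemma~\ref{lem:heights}(c), we have $\h(\alpha_m)\ge C_0N^4$ for a
non-negative integer $m=4\log N/\log d+O(1)$, and we may assume that $m<N$.
Taking $C_0$ large enough, we also have $A_nB_n\ne0$ for $n\ge m$. The numbers
$$
g(\alpha_n)=A_{n+1}/A_n^d,\qquad m\le n<N,
$$
have rank at least $N-m-C_0$, and hence so do $A_m,\ldots,A_N$. By
Section~\ref{sec:pre}, at least $N-m-C_0-\#S$ primes $\fp\notin S$ divide
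$A_m\cdots A_N$. For each of them, $\alpha_n\equiv0\pmod\fp$ for some
$n\le N$. \qed

\end{document}
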